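\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\sEnd}{\mathcal{E}nd\,}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fB}{\mathfrak{B}}
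\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\pD}{{}^{\mathrm p}\!D}
\newcommand{\pH}{{}^{\mathrm p}\!H}
\newcommand{\eps}{\varepsilon}

\begin{document}
\pagestyle{plain}

\title{Jacobian variety and equidistribution\\
--- Duke's theorem in every degree over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ideal classes of an extension $K/F$ of degree $n$ form a packet of torus
orbits for $\PGL_n$. Duke proved that these packets equidistribute when
$F=\mathbb{Q}$ and $n=2$. We prove equidistribution for every $n$, with a power
saving, when $F$ is a function field of characteristic greater than $n$ whose
constant field is large in terms of $n$. The saving is a power of the least
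discriminant of a subextension, and no splitting condition is imposed. The proof
rests on the matrix realization of the Jacobian and on the Lax form of its
invariant vector fields.
\end{abstract}

\maketitle

\section{Introduction}

An extension $K/F$ of global fields of degree $n$ gives a compact torus orbit
\begin{equation}\label{packet}
  K^\times\A_F^\times\backslash \A_K^\times
  \longrightarrow \PGL_n(F)\backslash \PGL_n(\A_F),
\end{equation}
called a packet, which records the ideal classes of $K$ as lattices over $F$.
For $F=\mathbb{Q}$ and $n=2$ it describes Heegner points or closed geodesics.
Duke \cite{Duke} showed that they equidistribute, with an error bounded by a
negative power of the discriminant.

The problem for $n\geq3$ goes back to Linnik \cite{Linnik}. Einsiedler,
Lindenstrauss, Michel and Venkatesh \cite{ELMV} solved it for cubic fields split
at a fixed place, and raised the questions of higher degree and of removing the
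local condition. Two recent preprints treat totally real fields of prime degree
\cite{OAprime} and totally real quartic fields without intermediate field
\cite{OAquartic}. These theorems give convergence without a rate.

Over a function field, $K/F$ corresponds to a cover of curves $\pi:X\to Y$, and
\eqref{packet} sends a line bundle $L$ to the vector bundle $\pi_*L$. For $n=2$,
equidistribution is deduced from period formulas and the Riemann hypothesis; see
\cite{AT,ST,Saettone}. For $n\geq3$ the period of a general automorphic form is
not expected to be given by such a formula \cite[\S2]{ELMV}, so this route is
not available.

Here we solve the problem over function fields in every degree, for maximal
orders and large constant fields. Let $g_0$ be the least genus of a field $K'$
with $F\subsetneq K'\subset K$. Suppose that the constant field has
$q\geq q_0(n)$ elements and characteristic $p>n$. We show that the integrals of a
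bounded function $\Phi$ of level $N$ over the packet and over the whole space
differ by at most
\[
  q^{-c\,g_0}\sup|\Phi|,\qquad c=c(n)>0,
\]
provided that $\operatorname{genus}(F)+\deg N+1\leq c\,g_0$ (Theorem \ref{main}
and Corollary \ref{adelic}). There is no local condition on $K$, and the
condition $g_0\to\infty$ is necessary for equidistribution (Remark
\ref{necessary}). We know of no earlier equidistribution theorem for varying
fields of degree $n\geq3$ over a function field, and of no power saving for such
fields over any global field. We do not treat small $q$, orders of large
conductor, or number fields.

The starting point is the description of the Jacobian used by Inoue, Konishi and
Yamazaki \cite{IKY}, which is due to Beauville \cite{Beauville} and
Beauville--Narasimhan--Ramanan \cite{BNR}. It has two parts. First, the line
bundles with a given direct image form the quotient of an affine variety of
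matrices by a gauge group. Second, the invariant vector field attached to a point
of $X$ acts through the commutator with a projector having a simple pole.

In \S2 we use the first part to bound Betti numbers, and the second to show that
$L\mapsto\pi_*L$ is smooth outside a set of codimension proportional to $g_0$.
In \S3 we combine this with the affineness of the level sets to get a vanishing
theorem. In \S4 we count points.

\subsection*{Remarks on related works}

The plan of proving equidistribution by comparing cohomology in high degrees and
bounding the remaining Betti numbers exponentially in the genus is that of Shende
and Tsimerman \cite{ST}. They applied it to the mixing problem for hyperelliptic
curves, where Sawin \cite{Sawin} supplied the Betti bound. Our Betti bound comes
from a general theorem of Wan and Zhang \cite{WZ}. The operations $\Psi_s$ in \S3
are, up to shift, the intertwining functors of Beilinson and Bernstein \cite{BB}.
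Equidistribution in two steps through an intermediate field, which we use in
\S4.3, appears for biquadratic number fields in the work of Wieser and Yang
\cite{WY}.

\section{Direct images of line bundles}

\subsection{Setting}

We fix $n\geq2$. Let $k$ be a finite field with $q$ elements and characteristic
$p>n$. Let $\pi:X\to Y$ be a morphism of degree $n$ between smooth projective
geometrically connected curves over $k$, of genera $g$ and $\gamma$, with
function fields $K$ and $F$. It is separable and tame. Let $N$ be an effective
divisor on $Y$, possibly zero. We put
\[
  g_0=\min\{\operatorname{genus}(K')\mid F\subsetneq K'\subset K\}\leq g,
  \qquad B=\gamma+\deg N+1 .
\]
The letters $\eps$ and $C$ stand for positive constants which may change from
line to line. They, and the constants implied by $O(\cdot)$, depend only on $n$.

Fix an integer $e$. Let $J$ be the variety of line bundles of degree
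$e+g-1-n(\gamma-1)$ on $X$, so that $\deg\pi_*L=e$ for $L\in J$, and choose a
Poincar\'e bundle on $X\times J$. Let $\Bun_N$ be the stack of pairs $(E,\iota)$,
where $E$ is a vector bundle of rank $n$ and degree $e$ on $Y$ and
$\iota:E|_N\cong\cO_N^{\,n}$. We fix an $\cO_N$-linear isomorphism
$\beta:(\pi_*\cO_X)|_N\cong\cO_N^{\,n}$. A line bundle $L\in J$ with a
trivialization $\tau$ over $\pi^*N$ then defines a point
\begin{equation}\label{push}
  (\pi_*L,\ \beta\circ\pi_*\tau)\in\Bun_N .
\end{equation}
The algebraic group $T$ of units of $\cO_{\pi^*N}$ acts on $\tau$, and on $\iota$
through $\beta$. Thus we get a morphism
\[
  f:J\longrightarrow[\Bun_N/T].
\]
A point of the target is a pair $(E,\theta)$, where $\theta$ extends the
$\cO_N$-module structure of $E|_N$ to that of a free $\cO_{\pi^*N}$-module of
rank one. Let $\Sigma\subset J$ be the closed set where $f$ is not smooth.
Outside $\Sigma$ the relative dimension of $f$ is a constant $r=g+O(B)$.

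Let $\Lambda$ be a line bundle of degree $e$ on $Y$. We write
\[
  P\overset{f}{\longrightarrow}\fB\longrightarrow\fM
\]
for the fibers of $J$, $[\Bun_N/T]$ and $\Bun_0$ over the point $\Lambda$ of the
Picard variety of $Y$, under the determinant. We put $P^\circ=P\setminus\Sigma$.
The scheme $P$ is projective, the stacks $\fB$ and $\fM$ are smooth and
connected, and $\dim\fB=O(B)$.

From here to the end of \S3 we work over $\bar k$ without changing the notation;
the number $g_0$ keeps its meaning. The {\it instability} of a vector bundle is
the difference $\delta(E)=\mu_{\max}(E)-\mu_{\min}(E)$ of its extreme
Harder--Narasimhan slopes. The condition $\delta\leq H$ defines an open substack
of finite type in $\fM$.

\begin{lemma}\label{sandwich}
Let $E$ have rank $n$ and $\delta(E)\leq H$. There are a line bundle $M$ of
degree $\mu(E)+O(H+B)$ and an effective divisor $D$ of degree $O(H+B)$ with
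$M^{\oplus n}\subset E\subset M(D)^{\oplus n}$. In particular
$\sEnd E\subset\cO(D)^{\oplus n^2}$ and $\dim\Aut E=O(H+B)$.
\end{lemma}

\begin{proof}
Take $\deg M=\lfloor\mu_{\min}(E)\rfloor-2\gamma$. Then $E\otimes M^{-1}$ is
globally generated. Choose $n$ generically independent sections, and let $D$ be
the divisor of their determinant.
\end{proof}

\subsection{Matrix realization}

For a point $b=(E,\theta)$ of $\fB$, let $W_b=P\times_{\fB}b$ be the {\it level
set} of $b$. Its points are the pairs formed by $L\in P$ and an isomorphism
$\pi_*L\cong E$ compatible with $\theta$.

\begin{proposition}[cf.\ {\cite[\S2.2]{IKY}}]\label{matrix}
\leavevmode
\begin{enumerate}
\item If $S$ is an affine scheme of finite type mapping to $\fM$, then
$P\times_{\fM}S$ is an affine scheme.
\item If $\delta(E)\leq H$, then $\sum_i\dim H^i_c(W_b,\Ql)\leq C^{g+H+B}$.
\end{enumerate}
\end{proposition}

\begin{proof}
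1: Let $(E_s)$ be the family over $S$. The linear maps
$A:\pi_*\cO_X\to\sEnd E_s$ are represented by a scheme affine over $S$, and the
algebra homomorphisms form a closed subscheme $Z$. An isomorphism
$\pi_*L\cong E_s$ gives a point of $Z$. Conversely, a point of $Z$ exhibits $E_s$
as the direct image of a torsion-free sheaf of rank one on $X$, that is, of a
line bundle. The same holds in families, by flatness. The isomorphisms of this
line bundle with the corresponding fiber of the Poincar\'e bundle form a
$\mathbb{G}_m$-torsor. Hence $P\times_{\fM}S$ is a $\mathbb{G}_m$-torsor over
$Z$, and is affine.

2: In the same way, $W_b$ is a $\mathbb{G}_m$-torsor over the scheme
$Z_b\subset\Hom(\pi_*\cO_X,\sEnd E)$ of algebra homomorphisms that restrict to
$\theta$ on $N$. This scheme is cut out by equations of degree at most two.

A twist of $\pi_*\cO_X$ by a line bundle of degree $-1$ has no sections, so
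$\mu_{\max}(\pi_*\cO_X)\leq\gamma$ by Riemann--Roch. Since
$\deg\pi_*\cO_X=n(\gamma-1)-(g-1)$, we get $\delta(\pi_*\cO_X)=O(g+B)$. Lemma
\ref{sandwich}, applied to $\pi_*\cO_X$ and to $E$, shows that the ambient vector
space has dimension $O(g+H+B)$.

By \cite[\S1.1]{WZ}, a subscheme of $\A^m$ defined by any number of equations of
degree at most $d$ has total compactly supported Betti number less than
$3(24d+12)^m$. Passing to a $\mathbb{G}_m$-torsor at most doubles it.
\end{proof}

\subsection{Lax vector fields and the critical locus}

We now bound $\Sigma$. Put $\kappa=g-\max(\dim\Sigma,0)$.

\begin{proposition}\label{critical}
We have $\kappa\geq\eps g_0-CB$.
\end{proposition}

Let $L$ be a line bundle on $X$ and $E=\pi_*L$. We call a rational endomorphism
$\varphi$ of $E$ {\it off-diagonal} if $\tr(a\varphi)=0$ for all $a\in K$. The
proposition reduces to the following lemma.

\begin{lemma}\label{offdiag}
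Let $m\geq0$. Suppose that, for every line bundle $L$ of some fixed degree,
$\pi_*L$ has a non-zero off-diagonal endomorphism whose divisor of poles has
degree at most $m$. Then $g_0=O(m+B)$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{critical}]
We may assume $\Sigma\neq\emptyset$. The tangent map of \eqref{push} is
\[
  H^1(Y,(\pi_*\cO_X)(-N))\longrightarrow H^1(Y,(\sEnd E)(-N)),
\]
and it is not surjective if $L\in\Sigma$. By Serre duality,
$\sEnd E\otimes\omega_Y(N)$ then has a non-zero section orthogonal to
$\pi_*\cO_X$. This gives an off-diagonal endomorphism with at most $2B$ poles.
For $x\in X$ we have $E\subset\pi_*(L(x))\subset E(\pi(x))$, so replacing $L$ by
$L(x)$ adds at most one pole.

If $Z$ is a proper irreducible closed subset of a component of $\Pic(X)$, then
$\dim(Z+X)>\dim Z$, because the differences of points of $X$ generate the
Jacobian. Hence the sum of $\Sigma$ and $\kappa$ copies of $X$ is a whole
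component. Lemma \ref{offdiag} applies with $m=2B+\kappa$.
\end{proof}

For the proof of Lemma \ref{offdiag}, let $\Omega$ be the function field of the
given component of $\Pic(X)$. Let $L$ be the generic line bundle on $X_\Omega$,
and $E=\pi_*L$. Take $y\in Y(\bar k)$ outside the branch locus, a local
coordinate $z$ at $y$, and $x\in\pi^{-1}(y)$. Let $\Pi_x$ be the projector of
$E|_y=\bigoplus_{x'\in\pi^{-1}(y)}L|_{x'}$ onto $L|_x$. The next lemma is the Lax
equation of \cite{Beauville} and \cite[\S3.2]{IKY}, in a form valid for any $Y$.

\begin{lemma}\label{lax}
Let $\varphi$ be off-diagonal, with poles bounded by an effective divisor $D$
defined over $\bar k$ and not containing $y$. There is an off-diagonal $\varphi'$
with poles bounded by $D+y$ such that $(z\varphi')(y)=[\Pi_x,\varphi(y)]$.
\end{lemma}

\begin{proof}
Let $\xi$ be a derivation of $\Omega$ over $\bar k$. On $X\setminus\{x\}$, and
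also near $x$, there are $\cO_X$-linear operators $\nabla$ on $L$ with
$\nabla(us)=\xi(u)s+u\nabla s$ for $u\in\Omega$. Their difference represents the
Kodaira--Spencer class of $\xi$ in $H^1(X,\cO_X)\otimes\Omega$. The
Kodaira--Spencer map of the Picard variety is an isomorphism, so we can choose
$\xi$ whose class is that of the principal part $1/z$ at $x$. After adding
functions to the two operators, we obtain a global $\nabla:L\to L(x)$ such that
$\nabla-1/z$ is regular at $x$.

On $E$, this operator is regular except for the polar part $\Pi_x/z$ at $y$. The
endomorphism $\varphi'=\nabla\varphi-\varphi\nabla$ therefore has the required
poles. Since $\nabla$ commutes with $a\in K$, we have
$\tr(a\varphi')=\xi(\tr(a\varphi))=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{offdiag}]
Fix an effective divisor $D$ of degree $m+\gamma$. By Riemann--Roch, we may
multiply each given endomorphism by a function so that its poles are bounded by
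$D$. Being off-diagonal is a linear condition on $H^0(Y,(\sEnd E)(D))$, so there
is a non-zero solution over $\Omega$ as well.

Let $S_j$ be the $\Omega(Y)$-span of the off-diagonal endomorphisms whose poles
are bounded by some divisor of degree at most $j$ defined over $\bar k$. These
spaces increase with $j$ and have dimension at most $n^2$. Hence
$S:=S_j=S_{j+1}\neq0$ for some $j\leq m+\gamma+n^2$. Choose a basis $(\varphi_i)$
of $S$ among the generators of $S_j$. For all but finitely many $y\in Y(\bar k)$
the $\varphi_i$ are regular and independent at $y$. Lemma \ref{lax} gives
$\varphi_i'\in S_{j+1}=S$, so the span of the $\varphi_i(y)$ is stable under
$[\Pi_x,\cdot\,]$ for every $x$ over $y$. As this holds for infinitely many $y$,
we get $[K,S]\subset S$.

Over a splitting field, $K$ spans the diagonal matrices and $S$ consists of
matrices with zero diagonal. Since $p\neq2$, the roots of $\mathfrak{gl}_n$ are
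distinct linear forms on the diagonal matrices. So $S$ becomes a sum of root
spaces, and therefore
\begin{equation}\label{KS}
  K\cdot S\subset S .
\end{equation}

We now specialize $L$, $S$ and the $\varphi_i$ to a general $\bar k$-point. Take
a line bundle $M$ on $Y$ with $-n<\chi(E\otimes M^{-1})\leq0$. Since $L$ is
general, $E\otimes M^{-1}$ has no sections. Thus $\mu_{\max}(E)<\mu(E)+1$ and
$\delta(E)\leq n$. By Lemma \ref{sandwich}, the generic fiber $V$ of $E$ has a
basis in which the matrices $\varphi_i$ have $O(m+B)$ poles.

Let $R=\{A\in\End_F(V)\mid AS\subset S\}$. This algebra contains $K$ by
\eqref{KS}, so $V$ is a simple $R$-module and the commutant $K'$ of $R$ is a
subfield of $K$. A non-zero left ideal of $\End_F(V)$ contains an element of
non-zero trace, so $R\neq\End_F(V)$. The density theorem gives $K'\neq F$.

Both $R$ and $K'$ are obtained by solving linear systems of size $O(1)$. By
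Cramer's rule, some $w\in K'\setminus F$ has a matrix with $O(m+B)$ poles. The
function $w$ is an eigenvalue of this matrix, so it has degree $O(m+B)$. Recall
Castelnuovo's inequality \cite[Theorem 3.11.3]{Sti}: a function field generated
by two subfields of genera $g_1,g_2$ and indices $n_1,n_2$ has genus at most
$n_1g_1+n_2g_2+(n_1-1)(n_2-1)$. Applied to $F$ and $\bar k(w)$, it shows that
$F(w)$ has genus $O(m+B)$.

The compositum of the $\operatorname{Gal}(\bar k/k)$-conjugates of $F(w)$ is
generated by at most $n$ of them. By the same inequality it has genus $O(m+B)$.
It descends to $k$, which proves the lemma.
\end{proof}

\section{Vanishing of cohomology}

\subsection{Null complexes}

Let $\F$ be a finite field of characteristic $\ell\neq p$ containing the $p$-th
roots of unity. A {\it complex} on a stack will mean a complex of $\F$-sheaves
with constructible cohomology, bounded below, and bounded on each open substack
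of finite type. Functors are derived, and Tate twists are omitted. We use the
perverse $t$-structure \cite{BBD,LO} and the following facts from
\cite[\S\S4.1--4.2]{BBD}, in which $u$ is a morphism of finite type
representable by schemes.
\begin{itemize}
\item[(P1)] On a smooth stack of dimension $d$, an object of $\pD^{\geq a}$ has
stalks in degrees $\geq a-d$. On a scheme, $D^{\geq a}\subset\pD^{\geq a}$.
\item[(P2)] If $u$ is affine, $u_*$ is right $t$-exact. If the fibers of $u$ have
dimension $\leq d$, then $u_*\pD^{\geq a}\subset\pD^{\geq a-d}$ and
$u_!\pD^{\leq a}\subset\pD^{\leq a+d}$.
\item[(P3)] If $u$ is smooth of relative dimension $d$, then $u^*[d]$ is
$t$-exact. If moreover its geometric fibers are non-empty and connected, the
perverse sheaves coming from the base are stable under subobjects, and
$u^*[d]\,\pH^{-d}(u_*\cF)$ is a subobject of $\cF$ for every perverse $\cF$.
\end{itemize}

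We call a complex $\cK$ on a stack $\mathfrak X$ {\it null} if
$H^*(\mathfrak X,\cL\otimes\cK)=0$ for every local system $\cL$. Such complexes
play the role of test functions of mean zero. Direct images and cones of null
complexes are null. So are pull-backs along a flag bundle $u$: every local system
on the total space comes from the base, and the cohomology sheaves of $u_*\F$ are
local systems.

Fix $y\in Y\setminus N$. Let $\fF\to\fB$ be the bundle of full flags in $E|_y$.
We regard a flag as a chain of bundles $(E_j)_{j\in\Z}$ with
\[
  E_0=E,\qquad E_{j+1}\subset E_j\ \text{ of colength one},\qquad
  E_{j+n}=E_j(-y).
\]
For $s\in\Z/n$, forgetting the $E_j$ with $j\equiv s$ defines a $\PP^1$-bundle
$p_s:\fF\to\fF_s$. For a complex $\cK$ on $\fF$, the adjunction map
$\cK\to p_s^!p_{s!}\cK=p_s^*p_{s*}\cK[2]$ gives a triangle
\begin{equation}\label{Psi}
  \cK[-2]\longrightarrow p_s^*p_{s*}\cK\longrightarrow\Psi_s\cK
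  \overset{+1}{\longrightarrow},
\end{equation}
which defines $\Psi_s\cK$.

\begin{proposition}\label{gain}
Let $\cK\in\pD^{\geq a}(\fF)$ be null, and let $s_1,\ldots,s_m$ be a sequence
containing every element of $\Z/n$. Then $\Psi_{s_m}\cdots\Psi_{s_1}\cK$ is null
and lies in $\pD^{\geq a+1}$.
\end{proposition}

\begin{proof}
By the remarks above, $\Psi_s$ preserves null complexes. By (P2), (P3) and
\eqref{Psi}, it preserves $\pD^{\geq a}$, and
\[
  \pH^a(\Psi_s\cK)=p_s^*[1]\,\pH^{-1}\bigl(p_{s*}\pH^a(\cK)\bigr).
\]
This is a subobject of $\pH^a(\cK)$ that comes from $\fF_s$. Put
$\cK'=\Psi_{s_m}\cdots\Psi_{s_1}\cK$. By (P3), $\pH^a(\cK')$ comes from $\fF_s$
for every $s$. The lemma below shows that it equals $\cL[\dim\fF]$ for a local
system $\cL$. By (P1),
\[
  H^{a-\dim\fF}(\fF,\cL^\vee\otimes\cK')=\End(\cL).
\]
Since $\cK'$ is null, $\cL=0$.
\end{proof}

\begin{lemma}
A perverse sheaf on $\fF$ that comes from $\fF_s$ for every $s$ is a local system
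shifted by $\dim\fF$.
\end{lemma}

\begin{proof}
We first show that any two points of $\fF$ are joined by a chain of fibers of the
$p_s$. Their bundles have the same determinant, so we can identify them over the
affine curve $Y\setminus\{y\}$, where they split into line bundles. The two
structures $\theta$ then differ by an automorphism of $E|_N$. As $p\nmid n$, we
can rescale it to have determinant one. It is then a product of elementary
matrices, and lifts to an automorphism over $Y\setminus\{y\}$. So the two points
differ only in their lattice chains at $y$. These chains are two chambers of the
building of $\SL_n$, and any two chambers are joined by a gallery.

It follows that all stalks of the perverse sheaf are isomorphic. Looking at a
general point, we see that it is $\cF[\dim\fF]$ for a sheaf $\cF$ of constant
rank. Let $j$ be the inclusion of a dense open set on which $\cF$ is a local
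system. By perversity $\cF$ has no sections with nowhere dense support, so
$\cF\subset R^0j_*j^*\cF$. Comparing ranks, we find that equality holds and that
all local monodromy is trivial. Hence $\cF$ is a local system.
\end{proof}

\subsection{Bundles of large instability}

We next show that a null complex has no stalks in low degrees at very unstable
bundles.

\begin{proposition}\label{cusp}
Let $\cK\in\pD^{\geq a}(\fB)$ be null. Its stalk at $(E,\theta)$ is concentrated
in degrees $\geq a+\delta(E)/(2n^3)-CB$.
\end{proposition}

\begin{lemma}\label{swap}
Let $c$ and $c'$ be distinct points of a fiber $\PP^1$ of $p_s$. Suppose that
$\PP^1\setminus\{c\}\to\fF$ is isomorphic to a constant morphism. Then
$\cK_c\cong(\Psi_s\cK)_{c'}$ for every complex $\cK$ on $\fF$.
\end{lemma}

\begin{proof}
The triangle \eqref{Psi} commutes with restriction to the fiber, and $\cK$ is
constant on $\A^1=\PP^1\setminus\{c\}$. By naturality of the adjunction, the
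first map of \eqref{Psi} at $c'$ is the composite
\[
  \cK_{c'}[-2]\overset{\cong}{\longrightarrow}R\Gamma_c(\A^1,\cK)
  \longrightarrow R\Gamma(\PP^1,\cK).
\]
Its cone is $\cK_c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cusp}]
By (P1) we may assume $\delta(E)>2nB$. The Harder--Narasimhan filtration has a
step $E'\subset E$, of rank $l$ and with quotient $E''$, such that
$\mu_{\min}(E')-\mu_{\max}(E'')\geq\delta(E)/n$. By Serre duality,
\begin{equation}\label{H1}
  H^1\bigl(Y,\sHom(E'',E')(-N-(2m+2)y)\bigr)=0
  \qquad\text{if }\ 2m+2B<\delta(E)/n .
\end{equation}

Let $z$ be a local coordinate at $y$, and let $v_1,\ldots,v_n$ be a local basis
of $E$ whose first $l$ members span $E'$. We consider chains that agree with
$(E,\theta)$ away from $y$, and in which each $E_j$ is spanned at $y$ by vectors
$z^{a_i(j)}v_i$. The step from $E_j$ to $E_{j+1}$ raises one exponent $a_i$. We
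label it $\mathsf S$ if $i\leq l$ and $\mathsf Q$ if $i>l$. We start from a chain
with $E_0=E$ whose word is the periodic repetition of
$\mathsf Q^{n-l}\mathsf S^l$.

A {\it move} exchanges two consecutive steps $\mathsf{QS}$, say those leading
from $E_{s-1}$ to $E_{s+1}$. It replaces a chain $c$ by another chain $c'$ in the
same fiber of $p_s$. We claim that Lemma \ref{swap} applies to each of the first
$m$ moves, if $m$ is as in \eqref{H1}.

During these moves, the exponents of any one lattice differ by at most $2m+1$.
Let $i\leq l<i'$ be the two indices involved in the move. Then
\[
  u=z^{a_i(s-1)}v_i,\qquad u'=z^{a_{i'}(s-1)}v_{i'}
\]
give a basis of $E_{s-1}/E_{s+1}$, and $c$ and $c'$ correspond to the lines
spanned by $u$ and $u'$ respectively. Let $\sigma$ be the local rational map that
sends $u'$ to $u$ and kills the $v_j$ with $j\neq i'$. It preserves $E_j$ for
$j\not\equiv s$.

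By \eqref{H1} there is a rational map $\tilde\sigma:E\to E''\to E'\subset E$
which is regular away from $y$, vanishes on $N$, and agrees with $\sigma$ modulo
$z^{2m+2}$. The difference $\tilde\sigma-\sigma$ sends each $E_j$ into $zE_j$ at
$y$, and $\tilde\sigma^2=0$. Thus $1+t\tilde\sigma$ $(t\in\A^1)$ preserves
$\theta$ and carries $c'$ isomorphically to the chain given by the line through
$u'+tu$. These chains fill $\PP^1\setminus\{c\}$, which proves the claim.

Moving the last $\mathsf Q$ of a block across the next $l$ letters $\mathsf S$
takes $l$ moves, and shifts the periodic word by one place. Repeating this $n$
times takes at most $n^2$ moves and uses every $s\in\Z/n$. Call this a round.
Condition \eqref{H1} allows at least $\delta(E)/(2n^3)-CB$ rounds.

Pull $\cK$ back to $\fF$. By Lemma \ref{swap}, its stalk at the first chain is a
stalk of the complex obtained by applying the corresponding operations $\Psi_s$.
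By Proposition \ref{gain}, each round raises the lower perverse bound by one. We
conclude by (P1).
\end{proof}

\subsection{Bundles of bounded instability}

In the remaining region we use the matrix realization.

\begin{proposition}\label{core}
Let $\cK$ be a complex on $\fB$ whose stalks lie in degrees $\geq0$ and vanish
where $\delta>H$. Then $H^i(P^\circ,f^*\cK)=0$ for $i<\kappa-C(H+B)$.
\end{proposition}

\begin{proof}
Let $U\subset\fM$ be the open substack $\delta\leq H$. By Lemma \ref{sandwich}
there is an effective divisor $D$ of degree $O(H+B)$ with
$H^0(Y,(\sEnd E)(-D))=0$ for all $E\in U$. The bundles in $U$ with a
trivialization over $D$ then form an algebraic space $\tilde U$ of finite type.
It is a torsor over $U$ under the connected group $G=\GL_n(\cO_D)$, of dimension
$O(H+B)$.

Let $v:P\times_{\fM}\tilde U\to P$ be the projection. Over the preimage of $U$,
the cohomology sheaves of $v_!\F$ are constant with stalks $H_c^*(G,\F)$. If
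$i_0$ and $i_1$ are the lowest degrees in which $H^*(P^\circ,f^*\cK)$ and
$H^*_c(G,\F)$ are non-zero, the projection formula gives
$H^{i_0+i_1}(P^\circ,v_!v^*f^*\cK)\neq0$. Since $i_1\leq2\dim G$, it suffices to
prove the assertion for $v_!v^*f^*\cK$. Stratifying $\tilde U$ by affine schemes
$S$, we reduce further to $u_!u^*f^*\cK$, where
\[
  u:W=P\times_{\fM}S\longrightarrow P .
\]
By Proposition \ref{matrix}, $W$ is affine, and hence so is $u$.

Let $\cG$ be the restriction of $u^*f^*\cK$ to $W^\circ=u^{-1}(P^\circ)$. It is
pulled back from the scheme $\fB\times_{\fM}S$ by a smooth morphism of relative
dimension $r$. By (P1) and (P3), $\cG\in\pD^{\geq r}$. Extend the Verdier dual of
$\cG$ by zero to $\cG'\in\pD^{\leq-r}(W)$, and put $\cF=u_*\cG'$. By (P2) we have
$\cF\in\pD^{\leq-r}(P)$, and
\begin{align*}
  H^i(P,\cF)=H^i(W,\cG')&=0\qquad(i>-r),\\
  H^i(P\cap\Sigma,\cF)&=0\qquad(i>-r+g-\kappa).
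\end{align*}
Since $P$ is projective, $H^i_c(P^\circ,\cF)=0$ for $i>-r+g-\kappa+1$. By
duality, $H^i(P^\circ,u_!\cG)=0$ for $i<\kappa+r-g-1$. Finally, $r-g=O(B)$.
\end{proof}

\subsection{The vanishing theorem}

Let $h:\A^1\to\fB$ be a family $(E_t,\theta_t)$. We call it {\it elementary} if
it is isomorphic to a constant family over $Y\setminus\{y\}$ for some
$y\notin N$. We put $W_h^\circ=P^\circ\times_{\fB}\A^1$. Fix a non-trivial
character $\psi$ of $\F_p$. For $\xi\in\bar k^\times$, let $\cA_\xi$ be the
Artin--Schreier sheaf attached to $\psi$ and to the function $\xi t$, on $\A^1$
or on $W_h^\circ$. The results of this section combine as follows.

\begin{theorem}\label{vanishing}
Let $h$ be elementary, with $\delta(E_t)\leq H$ for all $t$. Then
\[
  H^i_c(W_h^\circ,\cA_\xi)=0
  \qquad\text{for }\xi\neq0\text{ and }i>2g-\eps g_0+C(H+B),
\]
with coefficients in $\F$ or in $\Ql$.
\end{theorem}

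\begin{proof}
The $\ell$-adic case follows from the case of $\F$ by Nakayama's lemma. Put
$\cK=h_*\cA_{-\xi}$.

We first check that $\cK$ is null. For large $m$, the $E_t$ form a family of
subsheaves of colength $mn$ in $E_0(my)$, with quotients supported at $y$. The
descending chains of $mn$ successive modifications of $E_0(my)$ of length one at
$y$ form an iterated projective bundle, which maps to $\fB$. The morphism $h$
lifts to it at the generic point of $\A^1$, and hence everywhere by properness.
An iterated projective bundle is simply connected. So $h^*\cL$ is constant for
every local system $\cL$ on $\fB$, and
\[
  H^*(\fB,\cL\otimes\cK)=H^*(\A^1,h^*\cL\otimes\cA_{-\xi})=0 .
\]

By Lemma \ref{sandwich} the fibers of $h$ have dimension $O(H+B)$, so
$\cK\in\pD^{\geq-C(H+B)}$ by (P2). Its stalks lie in degrees $\geq0$. Let $j$ be
the inclusion of the open substack $\delta\leq H'$ of $\fB$, and consider the
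triangle $j_!j^*\cK\to\cK\to\cK''$. Proposition \ref{core} applies to
$j_!j^*\cK$, and Proposition \ref{cusp} bounds the stalks of $\cK''$ from below.
Thus $H^i(P^\circ,f^*\cK)=0$ for
\[
  i<\min\bigl(\kappa-C(H'+B),\ H'/(2n^3)-C(H+B)\bigr).
\]
Take $H'=\kappa/(2C)$. By Proposition \ref{critical}, the vanishing holds for
$i<\eps g_0-C(H+B)$.

By smooth base change, $H^i(P^\circ,f^*\cK)=H^i(W_h^\circ,\cA_{-\xi})$. The
scheme $W_h^\circ$ is smooth of pure dimension $r+1=g+O(B)$, so Poincar\'e
duality finishes the proof.
\end{proof}

\section{Equidistribution}

\subsection{Comparison of level sets}

We return to the field $k$. Let $\Pic_N(Y)$ be the group of isomorphism classes
of line bundles on $Y$ with a trivialization over $N$. A point
$b=(E,\iota)\in\Bun_N(k)$ has a determinant $\det b\in\Pic_N(Y)$. Taking
$\Lambda=\det E$, it also has a level set $W_b$ defined over $k$.

\begin{proposition}\label{compare}
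Let $b,b'\in\Bun_N(k)$ have instability at most $H$, and suppose
$\det b=\det b'$. Then
\[
  \bigl|\#W_b(k)-\#W_{b'}(k)\bigr|\leq C^{g+H+B}\,q^{w},
  \qquad w=g-\eps g_0+C(H+B).
\]
\end{proposition}

Let $k_a$ be the extension of $k$ of degree $a$.

\begin{lemma}\label{line}
For all large $a$ there is a morphism $h:\A^1\to\fB$ over $k_a$, elementary over
$\bar k$ and with instability $O(H+B)$, such that $h(0)$ and $h(1)$ are the
images of $b$ and $b'$.
\end{lemma}

\begin{proof}
Take $M\in\Pic_N(Y)$ of degree $\lfloor e/n-H\rfloor-2B$, and put
$R=\det b\otimes M^{1-n}\in\Pic_N(Y)$. For every geometric point $y\notin N$, the
sections of $E\otimes M^{-1}$ surject onto its restriction to $N+y$.

Consider the affine space of maps $M^{\oplus n-1}\to E$ whose restriction to $N$
gives the first $n-1$ vectors of the frame $\iota$. Failure of injectivity at a
given $y$ has codimension two. So the maps that embed $M^{\oplus n-1}$ as a
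subbundle form a non-empty open set, which has a $k_a$-point for all large $a$.

Such a point exhibits $E$ as an extension of $R$ by $M^{\oplus n-1}$, and $\iota$
as a splitting of this extension over $N$. Extensions with such a splitting are
classified by the vector space
\[
  V=H^1\bigl(Y,\sHom(R,M^{\oplus n-1})(-N)\bigr).
\]
The same applies to $b'$, with the same $V$. Let $h$ be given by the line through
the two classes. All slopes of its members lie between $\deg M$ and $\deg R$, so
their instability is $O(H+B)$. Over $\bar k$, the space $V$ is spanned by
principal parts at any one point $y\notin N$. Hence $h$ is elementary.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compare}]
Take $a$ and $h$ as in Lemma \ref{line}. Put $Q=q^{aj}$, and let $\psi_Q$ be the
composite of $\psi$ with the trace of $\F_Q$. Writing $W_b^\circ$ for the part of
$W_b$ over $P^\circ$, we have
\[
  \#W^\circ_b(\F_Q)-\#W^\circ_{b'}(\F_Q)
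  =\frac1Q\sum_{\xi\in\F_Q^\times}\bigl(1-\psi_Q(-\xi)\bigr)
   \sum_{x\in W_h^\circ(\F_Q)}\psi_Q\bigl(\xi\,t(x)\bigr).
\]
The Betti numbers of $\cA_\xi$ on $W_h^\circ$ are bounded independently of $\xi$,
by constructibility. By Deligne \cite{Deligne}, the Frobenius eigenvalues on
$H^i_c$ have absolute value at most $Q^{i/2}$. So Theorem \ref{vanishing} bounds
the right side by a multiple of $Q^w$, for $w$ of the stated form. Moreover
\[
  \dim(W_b\setminus W_b^\circ)\leq g-\kappa+\dim\Aut E\leq w
\]
after adjusting the constants, and likewise for $b'$. Hence
\begin{equation}\label{largeQ}
  q^{-ajw}\bigl|\#W_b(k_{aj})-\#W_{b'}(k_{aj})\bigr|
  \quad\text{is bounded as }j\to\infty .
\end{equation}

By the trace formula, $\#W_b(k_m)-\#W_{b'}(k_m)$ is a signed sum of $m$-th powers
of Frobenius eigenvalues on $H^*_c(W_b)$ and $H^*_c(W_{b'})$. Let $\Delta(m)$ be
the part of this sum coming from eigenvalues of absolute value greater than
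$q^w$. By \eqref{largeQ} the $a$-th powers of these eigenvalues cancel, so
$\Delta(a)=0$. This holds for all large $a$. As $\Delta$ is a linear combination
of exponentials with non-zero bases, it follows that $\Delta(1)=0$. The number of
the remaining eigenvalues is bounded by Proposition \ref{matrix}.
\end{proof}

\subsection{The first estimate}

We define two probability measures on the set of isomorphism classes in
$\Bun_N(k)$. The measure $\nu_X$ is the image under \eqref{push} of the uniform
measure on the finite set of pairs $(L,\tau)$ over $k$. The measure $\nu$ gives
$b$ a mass proportional to $1/\#\Aut b$. Under Weil's dictionary, $\nu$ comes
from Haar measure on the part of degree $e$ of $\GL_n(F)\backslash\GL_n(\A_F)$.
We write
\[
  \|\nu_X-\nu\|=\sum_b|\nu_X(b)-\nu(b)|.
\]
This does not depend on $\beta$, because $\GL_n(\cO_N)$ preserves $\nu$.

We use two classical formulas of Siegel and Weil \cite{Weil,HN}. The first is the
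mass formula for bundles of rank $n$ and degree $e$:
\begin{equation}\label{mass}
  \sum_E\frac1{\#\Aut E}
  =\frac{\#\Pic^0(Y)(k)}{q-1}\,q^{(n^2-1)(\gamma-1)}\,\zeta_Y(2)\cdots\zeta_Y(n).
\end{equation}
The second is the mean value theorem. For a line bundle $M$ on $Y$, it says that
the $\nu$-average of the number of non-zero maps $M\to E$ is
$q^{\chi(E\otimes M^{-1})}$.

\begin{proposition}\label{first}
There are $\eps_1,C_1>0$, depending only on $n$, such that $B\leq\eps_1g_0$
implies $\|\nu_X-\nu\|\leq C_1^{\,g}\,q^{-\eps_1g_0}$.
\end{proposition}

\begin{proof}
We compare the two measures on determinants, on bundles of large instability, and
on the remaining bundles.

We have $\det(\pi_*L,\beta\circ\pi_*\tau)
=\operatorname{Nm}(L,\tau)\otimes\det(\pi_*\cO_X,\beta)$. By class field theory,
the cokernel of $\operatorname{Nm}:\Pic_{\pi^*N}(X)\to\Pic_N(Y)$ is the Galois
group of the largest abelian subextension of $K/F$ with conductor at most $N$.
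This subextension is tame, so its genus is $O(B)$. If $\eps_1$ is small, the
genus is less than $g_0$, and the subextension is trivial. So the determinant is
uniformly distributed in degree $e$ under $\nu_X$. The same is true under $\nu$,
by invariance of Haar measure.

Let $M$ be a line bundle of degree $\lfloor(e+H)/n\rfloor-\gamma$. If
$\delta(E)>H$, then $\mu_{\max}(E)>(e+H)/n$, and $\Hom(M,E)\neq0$ by
Riemann--Roch. Also $\chi:=\chi(E\otimes M^{-1})\leq2n-H$. The mean value theorem
gives
\begin{equation}\label{tail1}
  \nu(\delta>H)\leq q^{2n-H}.
\end{equation}
For $E=\pi_*L$, the condition $\Hom(M,E)\neq0$ says that $L\otimes\pi^*M^{-1}$,
of degree $g-1+\chi$, is effective. By the Riemann hypothesis for $X$, there are
at most $2\cdot4^gq^m$ effective divisors of degree $m$, and
$\#J(k)\geq(\sqrt q-1)^{2g}\geq(q/6)^g$. Hence
\begin{equation}\label{tail2}
  \nu_X(\delta>H)\leq C^gq^{2n-H}.
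\end{equation}

A $k$-point of $W_b$ is the same as a pair $(L,\tau)$ together with an
isomorphism of \eqref{push} with $b$. So
$\#W_b(k)=\#\Aut b\cdot\#J(k)\cdot\#T(k)\cdot\nu_X(b)$, and
\[
  \rho(b):=\frac{\nu_X(b)}{\nu(b)}
  =\#W_b(k)\cdot\frac{\#\GL_n(\cO_N)}{\#J(k)\,\#T(k)}\sum_E\frac1{\#\Aut E}.
\]
By \eqref{mass}, the factor multiplying $\#W_b(k)$ is at most $C^gq^{-g+CB}$.
Suppose $H\leq g$. By Proposition \ref{compare}, on the part $\delta\leq H$ of
each fiber of the determinant, $\rho$ varies by at most
\[
  \eta=C^gq^{-\eps g_0+C(H+B)}.
\]

Each fiber has the same mass for both measures. So the masses of its part
$\delta\leq H$ differ by at most the sum of the masses of its part $\delta>H$.
Summing over the fibers, we get
\[
  \|\nu_X-\nu\|\leq2\eta+2\nu_X(\delta>H)+2\nu(\delta>H).
\]
Take $H$ to be a small multiple of $g_0$, and then take $\eps_1$ smaller still.
The assertion follows from \eqref{tail1} and \eqref{tail2}.
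\end{proof}

\subsection{Intermediate fields}

If $K/F$ has no intermediate field, then $g_0=g$, and Proposition \ref{first}
already gives a power saving for large $q$. We now remove the factor $C_1^{\,g}$
in general.

\begin{theorem}\label{main}
For every $n\geq2$ there are constants $c>0$ and $q_0$, depending only on $n$,
with the following property. Let $k$ have $q\geq q_0$ elements and characteristic
$p>n$. Let $X\to Y$ be a cover of degree $n$ of smooth projective geometrically
connected curves over $k$, and let $N$ be an effective divisor on $Y$ with
$\operatorname{genus}(Y)+\deg N+1\leq c\,g_0$. Then, in every degree $e$,
\[
  \|\nu_X-\nu\|\leq q^{-c\,g_0}.
\]
\end{theorem}

\begin{proof}
We use induction on $n$. Let $c'\leq1$ be a constant that works in all smaller
degrees, and put $\lambda=2/c'$. We take $c\leq\min(\eps_1,1/n)$. Note that
$g_0\geq1$.

Start from a field $F\subsetneq K_1\subset K$ of genus $g_0$. As long as some
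field $K_1\subsetneq K_2\subset K$ has genus less than $\lambda$ times that of
$K_1$, replace $K_1$ by $K_2$. This stops after at most $n$ steps. The genus
$g_1$ of the final $K_1$ satisfies $g_0\leq g_1\leq\lambda^ng_0$. If $K_1=K$,
Proposition \ref{first} proves the theorem for large $q$.

Otherwise $m=[K:K_1]$ satisfies $2\leq m<n$, and every field
$K_1\subsetneq K_2\subset K$ has genus at least $\lambda g_1$. Let $X_1$ be the
curve of $K_1$, and let $N_1$ be the pull-back of $N$ to $X_1$. We have
\[
  g_1+\deg N_1+1\leq g_1+nB\leq2g_1=c'\lambda g_1,
\]
so the induction hypothesis applies to $X\to X_1$ and $N_1$. Fix a basis of
$\cO_{N_1}$ over $\cO_N$, and choose $\beta$ compatibly with it. Then
\eqref{push} factors through bundles of rank $m$ on $X_1$ trivialized over $N_1$.
Let $\nu'$ be the image in $\Bun_N(k)$ of the Haar probability measure on those
bundles. Taking images does not increase distances, so
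\begin{equation}\label{step1}
  \|\nu_X-\nu'\|\leq q^{-2g_1}.
\end{equation}

The measure $\nu'$ does not depend on the cover $X\to X_1$. We estimate it by
replacing $X$ with a cover of moderate genus. Put
$s=\lceil2n(\lambda+n)g_1\rceil$. As $s\geq4g_1+3$, the curve $X_1$ has a closed
point $v$ of degree $s$ \cite[Corollary 5.2.10]{Sti}. By Riemann--Roch there is a
function $z\in K_1$ whose divisor of poles is $v$. Let $\tilde K=K_1(z^{1/m})$,
with curve $\tilde X$. It is totally ramified at $v$, so it has degree $m$ over
$K_1$ and constant field $k$. Its genus is at most $m(g_1+s)=O(g_0)$.

Let $F\subsetneq K'\subset\tilde K$. If $K'\subset K_1$, its genus is at least
$g_0$. If not, then $K'K_1/K_1$ is ramified at $v$, so $K'/F$ is ramified at a
place of $K'$ of degree at least $s/n$. By the Hurwitz formula, the genus of $K'$
is then at least $s/(2n)-n\geq\lambda g_1$.

Thus the induction hypothesis applies to $\tilde X\to X_1$, and Proposition
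\ref{first} applies to $\tilde X\to Y$. They give
\[
  \|\nu_{\tilde X}-\nu'\|\leq q^{-2g_1},\qquad
  \|\nu_{\tilde X}-\nu\|\leq C^{g_0}q^{-\eps_1g_0}.
\]
With \eqref{step1} we obtain
$\|\nu_X-\nu\|\leq2q^{-2g_0}+C^{g_0}q^{-\eps_1g_0}$. This proves the theorem for
small $c$ and large $q_0$.
\end{proof}

We restate the theorem adelically. Choose a basis of $K$ over $F$, so that
$\A_K=\A_F^n$ and $\A_K^\times\subset\GL_n(\A_F)$. Choose any
$x_K\in\GL_n(\A_F)$ with $x_K\widehat\cO_F^{\,n}=\widehat\cO_K$. The packet of
the maximal order is the image of $t\mapsto t\,x_K$ in \eqref{packet}.

\begin{corollary}\label{adelic}
Under the hypotheses of Theorem \ref{main}, let $\Phi$ be a bounded function on
$\PGL_n(F)\backslash\PGL_n(\A_F)$, invariant under the principal congruence
subgroup of level $N$. Then, for the invariant probability measures,
\[
  \Bigl|\int_{K^\times\A_F^\times\backslash\A_K^\times}\Phi(t\,x_K)\,dt
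  -\int_{\PGL_n(F)\backslash\PGL_n(\A_F)}\Phi(x)\,dx\Bigr|
  \leq q^{-c\,g_0}\sup|\Phi| .
\]
In particular, for fixed $F$, the packets equidistribute as $g_0\to\infty$.
\end{corollary}

\begin{proof}
An element $x\in\GL_n(\A_F)$ defines the bundle with local lattices
$x\widehat\cO_F^{\,n}$, trivialized over $N$ by $x^{-1}$. For $x=t\,x_K$ this is
\eqref{push}, with $\beta$ given by $x_K^{-1}$. The two integrals are the
averages, over $e=0,\ldots,n-1$, of the integrals of $\Phi$ against $\nu_X$ and
$\nu$.
\end{proof}

\begin{remark}\label{necessary}
The condition $g_0\to\infty$ cannot be dropped. A fixed $F$ has finitely many
separable extensions of bounded degree and genus. So if $g_0$ stays bounded along
a sequence, infinitely many of the fields $K$ contain one field $K'\neq F$. Their
packets lie in translates, by elements of the compact group
$\GL_n(\widehat\cO_F)$, of one proper closed orbit of $\GL_{[K:K']}(\A_{K'})$.
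Along a subsequence these elements converge, and every limit measure is supported
on a single translate.
\end{remark}

\subsection{Examples}

We take $Y=\PP^1$, with $q\geq q_0$, $p>n$ and $g_0$ large.

The case $N=0$: the theorem says that a splitting type $E$ occurs as $\pi_*L$
with probability asymptotically proportional to $1/\#\Aut E$. The type
$\cO(-1)^{\oplus n}$ defines the complement of the theta divisor $\Theta$ in
degree $g-1$. The type $\cO\oplus\cO(-1)^{\oplus n-1}$ defines the variety $J'$
of \cite{IKY}, the complement of an intersection of translates of $\Theta$. By
\eqref{mass},
\begin{align*}
  \frac{\#(J\setminus\Theta)(k)}{\#J(k)}
  &=\prod_{i=1}^{n-1}(1-q^{-i})+O(q^{-c\,g_0}),\\
  \frac{\#J'(k)}{\#J(k)}&=\prod_{i=2}^{n}(1-q^{-i})+O(q^{-c\,g_0}).
\end{align*}

The case of a split place at infinity: this is the analogue of a totally real
field. Choose $x_K$ at $\infty$ by means of the idempotents of
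$K\otimes k((1/t))$. The packet then projects to the union of the compact
diagonal orbits in
\[
  \PGL_n(k[t])\backslash\PGL_n\bigl(k((1/t))\bigr)
\]
attached to the ideal classes of the integral closure of $k[t]$ in $K$. Taking
for $N$ a multiple of $\infty$, we see that these orbits equidistribute. If $K$
has no intermediate field, the error is a negative power of the discriminant.

\begin{thebibliography}{99}

\bibitem{AT} S.~A.~Altu\u{g} and J.~Tsimerman,
{\it Metaplectic Ramanujan conjecture over function fields with applications to
quadratic forms}, Int. Math. Res. Not. (2014).

\bibitem{Beauville} A.~Beauville,
{\it Jacobiennes des courbes spectrales et syst\`emes hamiltoniens compl\`etement
int\'egrables}, Acta Math. 164 (1990), 211--235.

\bibitem{BNR} A.~Beauville, M.~S.~Narasimhan and S.~Ramanan,
{\it Spectral curves and the generalised theta divisor},
J. Reine Angew. Math. 398 (1989), 169--179.

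\bibitem{BB} A.~Beilinson and J.~Bernstein,
{\it A generalization of Casselman's submodule theorem}, in: Representation
theory of reductive groups, Progr. Math. 40, Birkh\"auser, 1983.

\bibitem{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne,
{\it Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{Deligne} P.~Deligne,
{\it La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980), 137--252.

\bibitem{Duke} W.~Duke,
{\it Hyperbolic distribution problems and half-integral weight Maass forms},
Invent. Math. 92 (1988), 73--90.

\bibitem{ELMV} M.~Einsiedler, E.~Lindenstrauss, Ph.~Michel and A.~Venkatesh,
{\it Distribution of periodic torus orbits and Duke's theorem for cubic fields},
Ann. of Math. 173 (2011), 815--885.

\bibitem{HN} G.~Harder and M.~S.~Narasimhan,
{\it On the cohomology groups of moduli spaces of vector bundles on curves},
Math. Ann. 212 (1975), 215--248.

\bibitem{IKY} R.~Inoue, Y.~Konishi and T.~Yamazaki,
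{\it Jacobian variety and integrable system --- after Mumford, Beauville and
Vanhaecke}, J. Geom. Phys. 57 (2007).

\bibitem{LO} Y.~Laszlo and M.~Olsson,
{\it The six operations for sheaves on Artin stacks I}, Publ. Math. IH\'ES 107
(2008); {\it Perverse $t$-structure on Artin stacks}, Math. Z. 261 (2009).

\bibitem{Linnik} Yu.~V.~Linnik,
{\it Ergodic properties of algebraic fields}, Springer, 1968.

\bibitem{OAprime} OpenAI,
{\it Equidistribution of prime-degree torus packets with arbitrary local type},
preprint, September 2026, github.com/openai/math.

\bibitem{OAquartic} OpenAI,
{\it Equidistribution of primitive quartic torus packets for arbitrary orders},
preprint, October 2026, github.com/openai/math.

\bibitem{Saettone} F.~M.~Saettone,
{\it Duke for Drinfeld}, arXiv:2606.21163.

\bibitem{Sawin} W.~Sawin,
{\it Bounds for the stalks of perverse sheaves in characteristic $p$ and a
conjecture of Shende and Tsimerman}, with an appendix by J.~Tsimerman,
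arXiv:1907.04850.

\bibitem{ST} V.~Shende and J.~Tsimerman,
{\it Equidistribution in $\mathrm{Bun}_2(\PP^1)$}, Duke Math. J. 166 (2017);
arXiv:1307.8237.

\bibitem{Sti} H.~Stichtenoth,
{\it Algebraic function fields and codes}, 2nd ed., Springer, 2009.

\bibitem{WZ} D.~Wan and D.~Zhang,
{\it Betti number bounds for varieties and exponential sums}, arXiv:2501.12623.

\bibitem{Weil} A.~Weil,
{\it Adeles and algebraic groups}, Progr. Math. 23, Birkh\"auser, 1982.

\bibitem{WY} A.~Wieser and P.~Yang,
{\it Two-step equidistribution for bi-quadratic torus packets}, preprint, 2022.

\end{thebibliography}

\end{document}
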